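# Logarithmic prismatic cohomology is an invariant of the generic fibre

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the logarithmic Hodge, de Rham and prismatic cohomology and the logarithmic THH of a semistable or log smooth $p$-adic formal scheme are functors of its rigid generic fibre. This holds for the complexes themselves, torsion included, and needs no properness. It follows from a local theorem, valid in every characteristic and dimension: these invariants do not change on passing to the limit of all blow-ups centred in the boundary. The proof uses no resolution of singularities. Its main tool is division with remainder over an arbitrary valuation ring.

## 1. Introduction

Logarithmic prismatic cohomology was introduced in [BLPØ], [Kos] and [KY] to extend integral $p$-adic Hodge theory to varieties with bad reduction. It is attached to a model of the variety. Two semistable models are not known to be connected by well-behaved blow-ups, and a morphism of varieties need not extend to given models. So it has been unclear whether the theory gives invariants of the variety. We prove that it does.

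### 1.1. Results

Throughout, $F$ denotes any of the following invariants.

- **(F1)** The derived exterior powers $L\Omega^j$ of Gabber's log cotangent complex over any base; derived log de Rham cohomology modulo a step of the Hodge filtration; its Hodge completion.
- **(F2)** Log THH as a cyclotomic $\mathbb E_\infty$-ring, and hence $\mathrm{TC}^-$, $\mathrm{TP}$ and $\mathrm{TC}$.
- **(F3)** The complexes $\widehat\Delta\{i\}$ of [BLPØ] with their Nygaard filtration and Frobenius, and hence the syntomic complexes $\mathbb Z_p(i)$.
- **(F4)** Derived log prismatic cohomology over a bounded pre-log prism [KY], with its Frobenius. This includes Breuil–Kisin and $A_{\inf}$-cohomology.

Let $V$ be a valuation ring of finite rank, possibly a field, with fraction field $K$. A *toric pair* $(A,M)$ over $V$ consists of a saturated submonoid $M\subset K^\times\times t^{\mathbb Z^d}$ that contains $V\setminus0$ and generates this group, together with its span $A\subset K[t_1^{\pm1},\dots,t_d^{\pm1}]$.

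A qcqs log scheme is *toroidal* if, étale locally, it has a strict étale map to the log scheme of a toric pair. Its *interior* is the open subscheme where the log structure is trivial.

Normal crossing pairs over a field are toroidal. So are semistable schemes over any such $V$, with or without horizontal boundary. So is every fs log smooth scheme over a discrete valuation ring $V$ with its standard log structure. Indeed, by [Kat89, Theorem 3.5] it is locally étale over some $V[P]/(e-\pi)$. After an étale extension of $V$ we may take $P^{\rm gp}$ free. Writing $e=ne'$ with $e'$ primitive exhibits this ring as a toric pair over $V[\pi^{1/n}]$.

**Theorem A.** *Let $X$ be toroidal with interior $U$. Let $\pi:\mathfrak X\to X$ be the limit of all blow-ups along finitely generated ideals that are trivial on $U$. Give $\mathfrak X$ the log structure of functions invertible on $U$. Then*
$$L\Omega^j_X\xrightarrow{\ \sim\ }R\pi_*L\Omega^j_{\mathfrak X}\qquad(j\ge0),$$
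*and $F(X)\simeq F(\mathfrak X)$ for every $F$ above.*

For a rigid space $Y$, viewed as an adic space, put $Y^+=(|Y|,\ \mathcal O_Y^+,\ \mathcal O_Y^+\cap\mathcal O_Y^\times)$. Sheafifying $F$ on $|Y|$ defines $F(Y^+)$ without reference to any model.

**Theorem B.** *Let $K$ be a complete rank one valued field of mixed characteristic $(0,p)$. Let $\mathcal Y$ be a log formal $\mathcal O_K$-scheme with rigid generic fibre $Y$. Suppose that $\mathcal Y$ is étale locally the completion of a finitely presented toroidal $\mathcal O_K$-scheme whose interior is its generic fibre; for example, $\mathcal Y$ may be semistable. Then there are natural equivalences*
$$F(\mathcal Y)^\wedge_p\simeq F(Y^+)^\wedge_p,\qquad R\Gamma(\mathcal Y,\mathcal O)\simeq R\Gamma(Y,\mathcal O_Y^+).$$

Thus every morphism of generic fibres acts on these invariants, compatibly with composition, products, filtrations and Frobenius. Two semistable models of one rigid space have canonically isomorphic log Hodge, log de Rham and prismatic complexes. In the proper case, their special fibres have the same log Hodge numbers.

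**Theorem C.** *Let $V$ be a valuation ring of finite rank with fraction field $K$. There is a functor $F^+$ on separated $K$-schemes of finite type with these properties.*

1. *$F^+(U)\simeq F(X)$ naturally, for every proper toroidal $V$-scheme $X$ with interior $U$.*
2. *$F^+$ satisfies Nisnevich descent.*
3. *If $K$ is perfect and $U$ is smooth, then $F^+(U)\simeq F^+(U\times\mathbb A^1)$.*

**Corollary D.** *Let $K$ be a complete discretely valued field of characteristic $0$. For every smooth $K$-variety $U$ there is an $\mathcal O_K$-lattice in $H^i_{\rm dR}(U/K)$, functorial in $U$. It equals the image of $H^i_{\rm logdR}(X/\mathcal O_K)$ for every proper fs log smooth $X$ with interior $U$.*

We do not prove that $F^+(U)$ has finitely generated cohomology when $U$ has no toroidal model. We also do not treat regular models in mixed characteristic that fail to be toroidal.

### 1.2. Earlier results

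*Independence of the semistable model.* Česnavičius and Koshikawa [ČK] proved that proper semistable models with torsion-free log de Rham cohomology define the same functorial lattice. They recover the lattice from étale cohomology. Theorem B removes torsion-freeness and properness, and identifies the complexes.

*Independence of the compactification.* Annala, Hoyois and Iwasa [AHI] proved this for log crystalline cohomology of smooth projective normal crossing compactifications; see also Park [Par]. Their method uses duality for schemes smooth and projective over the base. Chatzistamatiou and Rülling [CR] proved $Rf_*\mathcal O=\mathcal O$ for projective birational maps between two excellent regular schemes.

*Comparison with the limit of all blow-ups.* Merici, Rülling and Saito [MRS1] compare their tame de Rham–Witt cohomology with log crystalline cohomology over a perfect field. They assume a strong form of resolution, which they record as known in dimension at most $2$. The construction of [ESS] also assumes resolution. Elmanto and Morrow [EM] avoid resolution in the related non-logarithmic cdh comparison over fields. Theorem A is unconditional and includes mixed characteristic.

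*Rigid geometry.* Bartenwerfer and van der Put proved acyclicity on polydiscs for the sheaves defined by a strict bound $|f|<r$. The paper [MRS2] uses this to construct lattices in $H^i(-,\mathcal O)$. It notes that the required vanishing is not known for $\mathcal O^+$, and proposes a de Rham version as future work. Theorem B gives that vanishing, and Corollary D gives de Rham lattices.

### 1.3. Method

The central case is the affine line over a valuation ring $T$. We add the irreducible polynomials over $\operatorname{Frac}T$ to the log structure one at a time, in order of degree, performing all log blow-ups after each step. Division with remainder shows that the divisor about to be added is locally the spectrum of a valuation ring. Its residue term is therefore already the correct one.

The ordering by degree comes from the computation of the Milnor $K$-theory of $K(t)$ by Milnor and by Bass and Tate [Mil], [BT]. It is also close to MacLane's key polynomials. Limits of log blow-ups are Kato's valuative log spaces, and $\mathfrak X$ is a relative Riemann–Zariski space in the sense of Temkin [Tem].

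The affine line gives a smooth base change theorem. The torus action then reduces a toric pair to a valuation ring.

## 2. Preliminaries

### 2.1. Log differential forms

Write $L\Omega^j(A,M)=\wedge^jL_{(A,M)/k}$ for a pre-log ring $(A,M)$ over a base pre-log ring $k$. By default $k=\mathbb Z$. We use the following properties from [Ols, §8] and [BLPØ, §2].

- The complex $L$ commutes with filtered colimits and derived base change, and has transitivity triangles.
- For a strict map it is the ordinary cotangent complex.
- It is unchanged when an integral pre-log structure is replaced by the associated log structure.
- It vanishes for $(\mathbb Z[P],P)\to(\mathbb Z[Q],Q)$ when $P\subset Q\subset P^{\rm gp}$.

For $k\to k'\to(A,M)$, transitivity gives a natural finite filtration of $L\Omega^j_{(A,M)/k}$ with graded pieces
$$L\Omega^a_{k'/k}\otimes^L_{k'}L\Omega^{j-a}_{(A,M)/k'}.\tag{2.1}$$
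We record two further facts.

**(a)** Let $(R,P)\to(R',P')$ be strict. Suppose $m\in R$ is a nonzerodivisor in both rings and $R/m=R'/m$. Then $L\Omega^j(R,P)/m\simeq L\Omega^j(R',P')/m$. This follows from (2.1), since $L_{R'/R}/m=0$.

**(b)** An integral monoid $M$ is *valuative* if $g\in M$ or $g^{-1}\in M$ for each $g\in M^{\rm gp}$. Let $\mathcal M\subset R$ be a log structure of nonzerodivisors on a local ring. If $M$ is valuative and $M\to\mathcal M$ is surjective modulo $R^\times$, then $M$ is a chart for $\mathcal M$. Indeed, if two elements of $M$ have associated images, one is the other times an element of $M$ that becomes a unit.

### 2.2. Spaces

A *space* is a spectral topological space $Z$ with a sheaf of pre-log rings $(\mathcal O,\mathcal M)$. A pre-log ring counts as a one-point space.

Let $G$ be a functor from pre-log rings to complexes or spectra that commutes with filtered colimits. Sheafify $W\mapsto G(\mathcal O(W),\mathcal M(W))$ on the quasi-compact opens of $Z$, and let $G(Z)$ be the derived global sections. The stalks are $G(\mathcal O_z,\mathcal M_z)$.

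The sheaf condition on quasi-compact opens is the Mayer–Vietoris condition, which is preserved by colimits. So global sections commute with colimits of sheaves. Likewise $G(\lim Z_i)=\operatorname{colim}G(Z_i)$ for cofiltered limits along spectral maps, where the limit carries the colimit structure sheaves.

A spectral space of Krull dimension $n$ has homotopy dimension at most $n$ [CM, Theorem 3.12]. On such a space, equivalences are detected on stalks, and a connective sheaf has $(-n)$-connective sections.

**Changing the base.** Consider a map, or a square, of spaces over $k'$. The statement "$L\Omega^j$ takes it to an equivalence, or a cartesian square, for all $j$" holds over $k'$ if and only if it holds over $k$. This follows from (2.1) by induction on $j$. We use it freely.

### 2.3. Pairs

A *pair* is a pre-log ring $(A,M)$ in which $M$ is integral and maps to nonzerodivisors. An ideal is *admissible* if it is finitely generated and meets the image of $M$. Let $\mathfrak X(A,M)$ be the limit of the blow-ups of $\operatorname{Spec}A$ along admissible ideals, with
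$$\mathcal M=\mathcal O\cap\mathcal O[M^{-1}]^\times.$$
This space depends only on $A$ and $A[M^{-1}]$. It is functorial, and it turns filtered colimits of pairs into limits. Put
$$\Phi^j(A,M)=\operatorname{cofib}\big(L\Omega^j(A,M)\to L\Omega^j(\mathfrak X(A,M))\big).$$
Call the pair *acyclic* if $\Phi^j(A,M)=0$ for all $j$. For a valuation ring $W$, the pair $(W,W\setminus0)$ is acyclic, since all its blow-ups are trivial.

Unless we say otherwise, pairs have finite valuative dimension, so that limits of their blow-ups have finite Krull dimension. This condition holds for $\mathbb Z$ and for toric pairs. It passes to finite type algebras and to local rings of limits of blow-ups.

Admissible blow-ups of quasi-compact opens extend, and composites of admissible blow-ups are admissible [St, 080M, 080L]. This gives a formula for stalks. Let $(A,M)\to(A',M')$ be a map of pairs, let $Z$ be a cofiltered limit of admissible blow-ups of $\operatorname{Spec}A$, and let $f:\mathfrak X(A',M')\to Z$ be the induced map. Then
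$$(Rf_*L\Omega^j)_z=L\Omega^j(\mathfrak X(A'_z,M')),\tag{2.2}$$
where $A'_z$ is $A'\otimes_A\mathcal O_{Z,z}$ modulo $M'$-torsion.

**Lemma 2.1.** *For $y\in\mathfrak X(A,M)$, the set $\mathfrak p_y=\mathcal O_y\setminus\mathcal M_y$ is a prime ideal on which $\mathcal M_y$ acts invertibly. The quotient $T_y=\mathcal O_y/\mathfrak p_y$ is a valuation ring, and $\mathcal M_y$ is a chart for $T_y\setminus0$.*

*Proof.* For $f\in\mathcal O_y$ and $m\in\mathcal M_y$, the ideal $(f,m)$ is principal, so one of $f,m$ divides the other. Hence $\mathcal M_y$ is valuative. Also each $f\in\mathfrak p_y$ is divisible by each $m$, with $f/m\in\mathfrak p_y$.

If $f,g\in\mathfrak p_y$ and $f+g=m\in\mathcal M_y$, then $f/m$ or $g/m$ is a unit, which is impossible. So $\mathfrak p_y$ is an ideal. The remaining claims follow, using (b). ∎

## 3. Three local lemmas

**Lemma 3.1 (excision).** *Let $(A,M)$ be a pair and $\mathfrak a\subset A$ an ideal on which $M$ acts invertibly. Then $\Phi^j(A,M)\simeq\Phi^j(A/\mathfrak a,M)$.*

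*Proof.* First, $\Phi^j[M^{-1}]=0$ for every pair. To see this, work over the base $(A,M)$. For $j>0$, the stalks of $L\Omega^j$ on $\mathfrak X(A,M)$ vanish after inverting $M$. For $j=0$, admissible blow-ups become isomorphisms after inverting $M$. By (2.1), the claim follows over any base.

It therefore suffices to prove the lemma modulo each $m\in M$. By (a), $L\Omega^j(A,M)/m\simeq L\Omega^j(A/\mathfrak a,M)/m$.

Every admissible ideal contains $\mathfrak a$, so the two pairs have corresponding admissible ideals. Let $I$ be one, containing $m'\in M$, and let $f\in I$. The chart $A[I/f]$ contains $\mathfrak a[1/f]$, because $a/f^n=(a/m'^n)(m'/f)^n$. The quotient by this ideal is the corresponding chart for $A/\mathfrak a$.

Thus $\mathfrak X(A/\mathfrak a,M)$ is the closed subspace of $\mathfrak X(A,M)$ defined by $\mathfrak a\mathcal O\subset m\mathcal O$. It contains every point $y$ where $m$ is not a unit. At such a point, $\mathcal M_y/\mathcal O_y^\times$ is the monoid of principal ideals meeting $M$, and all of these contain $\mathfrak a\mathcal O_y$. So the map of stalks is strict. By (a), the sheaves $L\Omega^j/m$ agree. ∎

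**Lemma 3.2 (log blow-ups).** *Let $(A,M)$ be a pair with $A$ a domain and $M\subset A\setminus0$ a saturated monoid. Assume that*
$$A\otimes^L_{\mathbb Z[M]}\mathbb Z[M']\simeq A[M']\subset\operatorname{Frac}A\quad\text{for all monoids }M\subset M'\subset M^{\rm gp}.\tag{$*$}$$
*Let $Z$ be the limit of the blow-ups along ideals generated by finite nonempty subsets of $M$, with pre-log structure $M^{\rm gp}\cap\mathcal O_Z$. Then each stalk $M_z$ is valuative, $\mathcal O_{Z,z}$ is a localization of $A[M_z]$, and $L\Omega^j(A,M)\simeq L\Omega^j(Z)$ for all $j$.*

*Proof.* The assertions on stalks follow from the charts of the blow-ups. Work over the base $(A,M)$. By $(*)$ and base change, $L_{(A[M_z],M_z)/(A,M)}=0$. So it remains to show $R\Gamma(Z,\mathcal O)=A$.

By $(*)$, the Čech complex of each blow-up is the derived base change of the corresponding complex for $\mathbb Z[M]$. We may therefore replace $A$ by $\mathbb Z[M]$, and by a filtered colimit assume $M$ is finitely generated and saturated. Normalized monomial blow-ups are then cofinal. They are proper subdivisions of the cone of $M$, and for these $Rf_*\mathcal O=\mathcal O$ [Kat94, Theorem 11.3]. ∎

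Now let $M$ be valuative with group $N$, and let $J\subset N$ be nonempty with $MJ\subset J$. For a symbol $\phi$, put
$$M_J=M\sqcup J\phi\sqcup J^2\phi^2\sqcup\cdots\subset N\times\phi^{\mathbb Z}.$$
This is the filtered union of the monoids $M\times(m\phi)^{\mathbb N}$ for $m\in J$. In particular it is saturated. Let $\mathbb Z[M_J]\to\mathbb Z[M]$ kill the terms of positive degree in $\phi$.

**Lemma 3.3 (residues).** *Over the base $(\mathbb Z[M],M)$, every $\mathbb Z[M_J]$-algebra $A$ has a cofibre sequence*
$$L\Omega^j(A,M)\to L\Omega^j(A,M_J)\to L\Omega^{j-1}\big(A\otimes^L_{\mathbb Z[M_J]}\mathbb Z[M],\,M\big),$$
*functorial in $(J,A)$. If $J\phi$ maps to nonzerodivisors, the ring in the third term is $A/J\phi A$.*

*Proof.* The ring $P=\mathbb Z[M_J]$ is the filtered union of the polynomial rings $\mathbb Z[M][m\phi]$. This gives the last assertion.

Let $P_+$ be the augmentation ideal. Since $d(m\phi)=m\phi\,d\log\phi$, we have
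$$L\Omega^*(P,M)=P\oplus P_+\,d\log\phi,\qquad L\Omega^*(P,M_J)=P\oplus P\,d\log\phi.$$
The quotient is $\mathbb Z[M]\,d\log\phi$. This is an exact sequence of ordinary graded modules over $L\Omega^*(P,M)$, functorial in $J$.

Tensor it over $L\Omega^*(P,M)$ with $L\Omega^*(A,M)$. The graded algebra $L\Omega^*$ takes derived pushouts to derived tensor products, so we obtain the stated sequence. ∎

## 4. The affine line over a valuation ring

**Proposition 4.1.** *For every valuation ring $T$ of finite rank, the pair $(T[t],T\setminus0)$ is acyclic.*

The proof occupies this section. Put $K=\operatorname{Frac}T$ and $L=K(t)$.

### 4.1. The induction

Well-order the monic irreducible polynomials in $K[t]$ so that $t$ comes first and the degree never decreases. Let $N\subset L^\times$ be the group generated by $K^\times$ and an initial segment. Every element of $N$ is a quotient of two elements of $N\cap T[t]$.

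Let $X_N$ be the limit of the blow-ups of $\operatorname{Spec}T[t]$ along ideals generated by finite nonempty subsets of $N\cap T[t]$. Give it the pre-log structure $N\cap\mathcal O$. Put
$$\mathfrak X_N=\mathfrak X(T[t],N\cap T[t]),\qquad C^j_N=\operatorname{cofib}\big(L\Omega^j(X_N)\to L\Omega^j(\mathfrak X_N)\big).$$

For $N=K^\times$ we have $C_N^j=\Phi^j(T[t],T\setminus0)$. For $N=L^\times$ we have $X_N=\mathfrak X_N$, so $C_N^j=0$. The formation of $C_N^j$ commutes with increasing unions of groups $N$. By transfinite induction, it suffices to prove:

> If $\phi$ is the first polynomial outside $N$, and $N'=N\times\phi^{\mathbb Z}$, then $C^j_N\to C^j_{N'}$ is an equivalence for all $j$.

Push all four sheaves forward to $X_N$, and fix $x\in X_N$. Put $A=\mathcal O_{X_N,x}$ and $M=N\cap A$. Then $M$ is valuative with group $N$, and $A$ is a localization of $T[t][M]$. Define
$$J=\{m\in N: m\phi\in A\},\qquad I=J\phi A.$$
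The set $J$ is nonempty, since some nonzero scalar multiple of $\phi$ lies in $T[t]$.

Let $Z$ be the space attached to $(A,M_J)$ in Lemma 3.2. It is the part of $X_{N'}$ lying over $\operatorname{Spec}A$. By (2.2), we must show that the following square is cartesian for all $j$:
$$\begin{array}{ccc}L\Omega^j(A,M)&\longrightarrow&L\Omega^j(\mathfrak X(A,M))\\ \downarrow&&\downarrow\\ L\Omega^j(Z)&\longrightarrow&L\Omega^j(\mathfrak X(A,M_J)).\end{array}\tag{4.1}$$

Suppose $I=A$. Then some $u\in J\phi$ is a unit. Hence $Z=\operatorname{Spec}A$, $N'\cap A=M\times u^{\mathbb Z}$ and $A[M_J^{-1}]=A[M^{-1}]$. Both vertical maps are then equivalences.

**From now on assume $I\ne A$.**

### 4.2. Division with remainder

Put $D=K[t]_{(\phi)}$ and $K'=K[t]/(\phi)$, and let $\rho:D\to K'$ be the residue map. Note that $N\subset D^\times$.

**Lemma 4.2.** *We have $A\subset D$. The ring $T'=\rho(A)$ is a valuation ring of $K'$, we have $\rho(M)=T'\setminus0$, and $\rho$ induces an isomorphism $A/I\cong T'$.*

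*Proof.* Let $n=\deg\phi$. For $a\in K'$, let $s(a)\in K[t]$ be its representative of degree less than $n$. The map $s$ is additive. By the choice of ordering, every nonzero polynomial of degree less than $n$ lies in $N$. In particular $\rho:N\to K'^\times$ is surjective.

Since $I$ is a proper ideal of a local ring, $G=N\cap(1+I)$ is a subgroup of $A^\times$. We claim that
$$u\in N\ \text{ and }\ u-1\in N\phi\cup\{0\}\quad\Longrightarrow\quad u\in G.\tag{4.2}$$
The hypothesis is preserved by $u\mapsto u^{-1}$. As $M$ is valuative, we may therefore assume $u\in A$. Then $u-1$ is zero or lies in $A\cap N\phi=J\phi$. This proves (4.2).

We apply (4.2) twice. For $a,b\in K'^\times$, we have $s(a)s(b)=s(ab)+q\phi$, where $q=0$ or $\deg q<n$. Hence $s(a)s(b)/s(ab)\in G$. So $s$ induces a homomorphism $K'^\times\to N/G$.

Next let $\psi$ be a monic irreducible polynomial in $N$. Then $s(\rho\psi)$ equals $\psi$ if $\deg\psi<n$, and $\psi-\phi$ if $\deg\psi=n$. In either case $\psi/s(\rho\psi)\in G$. These $\psi$ and $K^\times$ generate $N$, so
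$$g\in s(\rho g)\,G\qquad\text{for all }g\in N.\tag{4.3}$$

Define $T'=\{a\in K':s(a)\in A\}$. This is an additive subgroup of $K'$. By (4.3), an element $g\in N$ lies in $M$ exactly when $\rho(g)\in T'$. Hence $T'\setminus0=\rho(M)$, which is a valuative monoid with group $K'^\times$. So $T'$ is a valuation ring of $K'$.

The map $s$ induces a ring homomorphism $\bar s:T'\to A/I$. It is local: if $s(a)$ is a unit of $A$, then $s(a)^{-1}\in M$, so $a^{-1}\in T'$.

Put $R=T[t][M]$. We claim that $\rho(R)\subset T'$ and that $\bar s\rho:R\to A/I$ is the natural map. On $M$, which contains $T\setminus0$, this is (4.3). The remaining generator $t$ either lies in $M$, or equals $\phi$ and is killed by both maps. This proves the claim.

Since $\bar s$ is local, elements of $R$ that are units in $A$ map to units of $T'$. So $A\subset D$ and $\rho(A)=T'$. The induced map $A/I\to T'$ is inverse to $\bar s$. ∎

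**Lemma 4.3.** *The pair $(A,M_J)$ satisfies $(*)$.*

*Proof.* Put $P=\mathbb Z[M_J]$. We show that for every nonempty $M_J$-stable subset $\Sigma\subset N'$, the complex $A\otimes^L_P\mathbb Z[\Sigma]$ is discrete and embeds in $L$.

By a filtered colimit, we may assume $\Sigma$ is finitely generated. Let $a$ and $b$ be the least and greatest degrees in $\phi$ of its generators. Write $\Sigma_r$ for its part of degree $r$.

The set $\Sigma_{\ge b}$ is generated by $\Sigma_b$. Since $M$ is valuative, it is a filtered union of sets $gM_J$. So $\mathbb Z[\Sigma_{\ge b}]$ is flat over $P$. For the same reason, each $\mathbb Z[\Sigma_r]=\mathbb Z[\Sigma_{\ge r}]/\mathbb Z[\Sigma_{>r}]$ is flat over $\mathbb Z[M]$.

By Lemmas 3.3 and 4.2, $A\otimes^L_P\mathbb Z[M]=T'$. Thus $A\otimes^L_P\mathbb Z[\Sigma]$ is an iterated extension of one flat $A$-module and finitely many flat $T'$-modules. It is therefore discrete and has no $M$-torsion. After inverting $M$ it becomes $\phi^aA[M^{-1}]\subset L$. ∎

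### 4.3. Comparing residues

Work over the base $(\mathbb Z[M],M)$. By Lemmas 3.2 and 4.3, the lower left corner of (4.1) is $L\Omega^j(A,M_J)$. By Lemmas 3.3 and 4.2, the cofibre of the left vertical map is $L\Omega^{j-1}(T',M)$.

Now consider the right vertical map. The ring $A[M^{-1}]$ is a localization of $K[t]$, hence a principal ideal domain. So every nonzero finitely generated ideal of $A$ becomes admissible after multiplication by a suitable element of $L^\times$. As ringed spaces, $\mathfrak X(A,M)$ and $\mathfrak X(A,M_J)$ are therefore both the space of all valuation rings $W$ of $L$ containing $A$.

Their log structures at $W$ consist of the elements that are invertible in $W[M^{-1}]$ and in $W[M^{-1}][\phi^{-1}]$, respectively. The ring $W[M^{-1}]$ is a valuation ring containing $K[t]$. So the two log structures can differ only if $W[M^{-1}]=D$.

The points $W\subset D$ form a closed subset. They are the preimages under $\rho$ of the valuation rings of $K'$ containing $T'$. All of them are generizations of $W_0=\rho^{-1}(T')$. The global sections of a sheaf supported on this closed subset are therefore its stalk at $W_0$.

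At $W_0$, the two log structures are $W_0\setminus\phi D$ and $W_0\setminus0$. By Lemma 4.2 and (b), they have the valuative charts $M$ and $M_N$, where $M_N$ is the monoid of Lemma 3.3 with $J=N$. So the cofibre of the right vertical map is
$$\operatorname{cofib}\big(L\Omega^j(W_0,M)\to L\Omega^j(W_0,M_N)\big)=L\Omega^{j-1}(W_0/\phi D,\,M).$$

By functoriality of Lemma 3.3 for $(J,A)\to(N,W_0)$, the map between the two cofibres is induced by $A/I\to W_0/\phi D$. This is the identity of $T'$. Hence (4.1) is cartesian, and Proposition 4.1 is proved. ∎

## 5. Smooth base change and toric pairs

In this section, $\Phi^j(A,M)$ is computed over the base $(A,M)$ itself.

**Theorem 5.1.** *Let $(A,M)$ be any pair, with no restriction on dimension, and let $A'$ be a smooth $A$-algebra. Then*
$$A'\otimes_A\Phi^j(A,M)\simeq\Phi^j(A',M).$$
*If $A'$ is étale, then also $A'\otimes_AL\Omega^j(\mathfrak X(A,M))\simeq L\Omega^j(\mathfrak X(A',M))$ over any fixed base.*

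*Proof.* By filtered colimits, assume $A$ and $M$ are finitely generated. The first assertion is compatible with composition. Once it is known for étale maps, it is local on $\operatorname{Spec}A'$. So we may assume that $A'$ is étale or that $A'=A[t]$.

Push forward along $\mathfrak X(A',M)\to\mathfrak X(A,M)$. By (2.2) and base change for $L$, both assertions reduce to the acyclicity of $(A'\otimes_A\mathcal O_y,\mathcal M_y)$ for each $y\in\mathfrak X(A,M)$.

Apply Lemma 3.1 to the ideal $A'\otimes_A\mathfrak p_y$. By Lemma 2.1, we are reduced to the pair $(A'\otimes_AT_y,\ T_y\setminus0)$.

For $A'=A[t]$, this is Proposition 4.1. For étale $A'$, each local ring of $A'\otimes_AT_y$ is a valuation ring with the same value group as the local ring of $T_y$ below it [St, 0ASJ]. So all admissible blow-ups are trivial, and $T_y\setminus0$ is a chart for $\mathcal M$. The pair is acyclic. ∎

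The theorem extends to filtered colimits of smooth algebras, and in particular to localizations.

**Theorem 5.2.** *Every toric pair $(A,M)$ is acyclic.*

*Proof.* **Step 1: reduction to valuative $M$.** Put $M_V=V\setminus0$, and let $M'$ be a monoid with $M\subset M'\subset M^{\rm gp}$. Each nonempty set $M'\cap K^\times t^u$ is a filtered union of sets $gM_V$. Hence $V\otimes^L_{\mathbb Z[M_V]}\mathbb Z[M']$ is the span of $M'$ in $K[t^{\pm1}]$. Applying this to both $M$ and $M'$ gives $(*)$.

By Lemma 3.2 and (2.2), it suffices to treat the pairs $(\mathcal O_{Z,z},M_z)$. These are localizations of toric pairs with valuative monoid. By Theorem 5.1, we may assume $M$ is valuative.

**Step 2: a localization is a valuation ring.** The ring $A$ is $\mathbb Z^d$-graded, and its nonzero homogeneous elements are exactly the elements of $M$. Let $\mathfrak n$ be the span of $M\setminus M^\times$. Every nonzero homogeneous element of $A/\mathfrak n$ is a unit, so $\mathfrak n$ is prime. Its complement $S$ consists of the elements having at least one term in $M^\times$.

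A nonzero element of $A$ has a term that divides all its other terms. So it lies in $M\cdot S$. Consequently $W=S^{-1}A$ is a valuation ring, and $M$ is a chart for $W\setminus0$. Thus
$$W\otimes_A\Phi^j(A,M)=\Phi^j(W,M)=0.\tag{5.1}$$

**Step 3: the torus action.** Let $A'=A[s_1^{\pm1},\dots,s_d^{\pm1}]$. Let $\iota:A\to A'$ be the inclusion, and define $\sigma:A\to A'$ by $\sigma(ct^u)=ct^us^u$. These maps differ by an automorphism of $A'$, so both are smooth.

The monoids $\iota(M)$ and $\sigma(M)$ are charts for the same log structure. Theorem 5.1 therefore gives an equivalence of $A'$-modules
$$A'\otimes_{\iota,A}\Phi^j(A,M)\simeq A'\otimes_{\sigma,A}\Phi^j(A,M).$$
By (5.1), the right side vanishes after inverting $\sigma(S)$.

Every element of $\sigma(S)$, viewed as a Laurent polynomial in $s$, has a unit coefficient. So it is nonzero in $\kappa(\mathfrak q)[s^{\pm1}]$ for every prime $\mathfrak q$ of $A$. Hence $\iota:A\to\sigma(S)^{-1}A'$ is faithfully flat, and $\Phi^j(A,M)=0$. ∎

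## 6. The other invariants, and Theorem A

We now define each $F$ on finite-dimensional spaces. We check that it is built from the functors $L\Omega^j$ by shifts, extensions, limits and colimits. It follows that $F$ inverts every map, and makes cartesian every square, for which all the $L\Omega^j$ do so. The same implication holds modulo $p$.

**(F1).** Use the Hodge filtration, and take its limit after sheafifying.

**(F2).** The forgetful functor from cyclotomic spectra to spectra is exact and preserves colimits. So the construction of §2.2 can be made in cyclotomic spectra. We obtain $\mathrm{TC}^-$, $\mathrm{TP}$ and $\mathrm{TC}$ from the resulting $\mathrm{THH}(Z)$.

By [BLPØ, §§2–3], $\mathrm{THH}\otimes_{\mathrm{THH}(\mathbb Z)}\mathbb Z=\mathrm{HH}$, and log $\mathrm{HH}$ has the Hochschild–Kostant–Rosenberg filtration with graded pieces $L\Omega^j[j]$. The Postnikov filtration of $\mathrm{THH}(\mathbb Z)$ filters $\mathrm{THH}$ with graded pieces $\mathrm{HH}\otimes^L_{\mathbb Z}\pi_n\mathrm{THH}(\mathbb Z)[n]$. The groups $\pi_n\mathrm{THH}(\mathbb Z)$ are finitely generated. In both filtrations the $n$-th step is $n$-connective, so both remain complete on a finite-dimensional space.

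**(F3).** On log quasiregular semiperfectoid rings, $p$-complete $\mathrm{THH}$ and $\mathrm{HH}$ are even, and $\pi_{2j}\mathrm{HH}=(L\Omega^j)^\wedge_p[-j]$ [BLPØ, §§5, 7]. The Nygaard graded pieces of $\widehat\Delta\{i\}=\pi_{2i}\mathrm{TP}$ are the groups $\pi_{2a}\mathrm{THH}$.

We analyse these by a device from [BMS, §11] and [KN]. Map $\mathbb S[z]\to\mathbb Z$ by $z\mapsto p$, and put $E=\mathrm{THH}(-/\mathbb S[z];\mathbb Z_p)$. Then $\pi_*E(\mathbb Z)=\mathbb Z_p[u]$ by [BMS, Proposition 11.10], so $E/u=\mathrm{HH}^\wedge_p$. Thus $E$ is even on these rings, and $\pi_{2a}E$ is a finite extension of the $(L\Omega^j)^\wedge_p[-j]$ for $j\le a$.

The map $\mathrm{HH}(\mathbb Z[z])\to\mathbb Z[z]$ has fibre $\mathbb Z[z][1]$. This gives a fibre sequence $\mathrm{THH}^\wedge_p\to E\to E[2]$, and hence natural exact sequences
$$0\to\pi_{2a}\mathrm{THH}^\wedge_p\to\pi_{2a}E\to\pi_{2a-2}E\to0.$$
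By log quasisyntomic descent, each functor $(\mathcal N^{\ge a}\widehat\Delta\{i\}/\mathcal N^{\ge b})/p^n$ is a finite extension of shifts of the $L\Omega^j/p^n$.

Left Kan extend these functors from log polynomial algebras to all pre-log rings. This does not change their values on log quasisyntomic rings, since that is true for $L\Omega^j$. Then apply §2.2, and take the limit over $b$ and $n$.

Frobenius passes to this limit. Indeed, over a perfectoid base it sends $\mathcal N^{\ge b}\widehat\Delta\{i\}$ into $\varphi(\xi)^{b-i}\widehat\Delta\{i\}$, where $\xi$ generates $\ker\theta$, and $\varphi(\xi)\in(p,\mathcal N^{\ge1})$. On $p$-torsion-free quasiregular semiperfectoid covers of polynomial algebras, the quotients above are discrete. So Frobenius defines a map of the pro-systems indexed by $(b,n)$.

**(F4).** Let $I$ be the ideal of the prism. By the Hodge–Tate comparison of [KY], $\Delta/I$ has an exhaustive increasing filtration, linear over the ring of functions, with graded pieces $(L\Omega^j\{-j\})^\wedge_p[-j]$. Apply §2.2 modulo powers of $(p,I)$, and take the limit.

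**Proof of Theorem A.** For qcqs étale $X'\to X$, let $\mathfrak X'$ be the corresponding limit of blow-ups. The presheaf $X'\mapsto L\Omega^j(\mathfrak X')$ is a quasi-coherent complex on $X_{\text{ét}}$. To see this, blow up so that the boundary is Cartier, cover by affines where it is principal, and apply the étale case of Theorem 5.1. In particular, this presheaf is an étale hypersheaf.

The same holds for $X'\mapsto F(\mathfrak X')$. For (F1), THH and (F3), the descriptions above use only limits and finite extensions. For (F4), the linear filtration shows that the reduction modulo $(p,I)$ is again quasi-coherent.

Recall that $F(X)$ is defined by étale descent from the values of $F$ on affines with charts. The natural maps $F(\mathcal O(X'),\mathcal M_X(X'))\to F(\mathfrak X')$ thus induce $F(X)\to F(\mathfrak X)$, and we may check the theorem étale locally.

Locally $X$ is given by $(A',M)$, with $A'$ étale over a toric pair $(A,M)$. This pair is acyclic by Theorems 5.1 and 5.2. That proves the theorem for all $L\Omega^j$, and hence for $F$. ∎

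## 7. Proofs of the applications

### Proof of Theorem B

By gluing, assume $\mathcal Y$ is qcqs. Let $R$ be a $p$-torsion-free $\mathcal O_K$-algebra whose completion is topologically of finite type. Let $Y_R$ be the rigid generic fibre of $\operatorname{Spf}\widehat R$.

The space $|Y_R|$ is the limit of the admissible formal blow-ups of $\operatorname{Spf}\widehat R$. The sheaf $\mathcal O^+/p^n$ is the colimit of their structure sheaves modulo $p^n$ [FK, Chapter II, Appendix A]. These formal blow-ups are the completions of the admissible blow-ups of $(R,p^{\mathbb N})$.

So there is a natural map $Y_R^+\to\mathfrak X(R,p^{\mathbb N})$. It identifies $|Y_R|$ with the locus where $p$ is not a unit, and it induces isomorphisms on stalks modulo every $p^n$. It is strict: on both sides, $\mathcal M_y/\mathcal O_y^\times$ is the monoid of principal ideals containing a power of $p$.

The sheaf $L\Omega^j/p$ vanishes off this locus, and $|Y_R|$ has finite dimension. By (a),
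$$L\Omega^j(\mathfrak X(R,p^{\mathbb N}))/p\simeq L\Omega^j(Y_R^+)/p.\tag{7.1}$$

An étale map of affine formal schemes is the completion of an étale ring map. By (7.1) and Theorem 5.1, the presheaf $\mathcal Y'\mapsto L\Omega^j(Y'^+)/p$ is quasi-coherent on $\mathcal Y_{\text{ét}}$. As in §6, it follows that $\mathcal Y'\mapsto F(Y'^+)^\wedge_p$ is an étale hypersheaf.

We may thus assume that $\mathcal Y$ is the completion of $(A',M)$, with $A'$ étale over a toric pair and $A'[M^{-1}]=A'[1/p]$. Then $\mathfrak X(A',M)=\mathfrak X(A',p^{\mathbb N})$. Acyclicity and (7.1) give $L\Omega^j(A',M)/p\simeq L\Omega^j(Y^+)/p$ for all $j$. By §6, the first assertion follows.

The map $R\Gamma(\mathcal Y,\mathcal O)\to R\Gamma(Y,\mathcal O^+)$ is an equivalence modulo $p$ by the case $j=0$. It is an equivalence after inverting $p$ by Tate acyclicity. Hence it is an equivalence. ∎

With $p$ replaced by a pseudo-uniformizer, this proves the statement about $\mathcal O^+$ over every complete non-archimedean field.

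### Proof of Theorem C

Since $V$ has finite rank, $K=V[1/a]$ for some $a$. So $U$ is of finite type over $V$ and has a Nagata compactification $X$ [Con, Theorem 4.1]. After a blow-up, the boundary is Cartier. Let $\mathfrak X_U$ be the limit of the blow-ups of $X$ centred in the boundary.

These blow-ups are cofinal among all compactifications [Con, Theorem 2.11]. So $\mathfrak X_U$ is independent of $X$, and closures of graphs make it functorial in $U$. Put
$$F^+(U)=F(\mathfrak X_U).$$
Part (1) is Theorem A. By §6, it suffices to prove (2) and (3) for the $L\Omega^j$.

Push forward to $\mathfrak X_U$ and fix a point $y$. By Lemma 2.1, $\mathcal O_y=B\times_\kappa T$. Here $B$ is a local ring of $U$ with residue field $\kappa$, and $T$ is a valuation ring of $\kappa$. For $U'\to U$, the stalk at $y$ of the direct image is $L\Omega^j$ of the limit of the compactifications of $U'_B$ over $\mathcal O_y$.

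By Theorem 5.1, we may replace $\mathcal O_y$ by its henselization along $\mathfrak p_y$, which is faithfully flat and ind-étale. This henselization is $B^h\times_\kappa T$, since being henselian along an ideal depends only on that ideal as a non-unital ring.

Every elementary Nisnevich square splits over the henselian local ring $B^h$. This proves (2).

For (3), $\kappa/K$ is separably generated and $B$ is essentially smooth over $K$. So $B^h\cong\kappa[z_1,\dots,z_c]^h_{(z)}$. Therefore $B^h\times_\kappa T$ is a henselization of
$$T+(z)\kappa[z]=\bigcup_{b\in T\setminus0}T[z_1/b,\dots,z_c/b].$$
It is thus ind-smooth over $T$, and $T\setminus0$ is a chart for its log structure.

Compactify $\mathbb A^1$ by $\mathbb P^1$ over this ring, with log structure also at $\infty$. Its two standard charts are acyclic by Theorems 5.1 and 5.2. The relative Hodge cohomology of the limit of compactifications is therefore that of $(\mathbb P^1,\infty)$. It consists of $R\Gamma(\mathbb P^1,\mathcal O)$, which is the base ring, and
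$$R\Gamma(\mathbb P^1,\Omega^1(\log\infty))=R\Gamma(\mathbb P^1,\mathcal O(-1))=0.$$
This proves (3). ∎

### Proof of Corollary D

Let $F$ be derived log de Rham cohomology over $(\mathcal O_K,\mathcal O_K\setminus0)$, modulo the $(i+2)$-nd step of the Hodge filtration. For log smooth $X$ we have $H^iF(X)=H^i_{\rm logdR}(X/\mathcal O_K)$.

By the étale case of Theorem 5.1, $F^+(U)\otimes K$ is the same construction carried out over the field $K$. Apply Theorem C(1) to a Hironaka compactification of $U$. This gives $H^iF^+(U)\otimes K=H^i_{\rm dR}(U/K)$.

Let $\Lambda(U)$ be the image of $H^iF^+(U)$. It is functorial and spans $H^i_{\rm dR}(U/K)$. By Theorem C(1), it has the stated value on log smooth models.

It remains to show that $\Lambda(U)$ is finitely generated. We may assume $U$ is connected. By [dJ, Theorem 6.5], there is an alteration $U'\to U$ such that $U'$ is the interior of a projective strictly semistable pair $X'$ over $\mathcal O_{K'}$, with $K'/K$ finite.

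Pullback along this alteration is injective on de Rham cohomology. By functoriality and Theorem C(1), it sends $\Lambda(U)$ into the image of $H^i_{\rm logdR}(X'/\mathcal O_{K'})$. This image is finitely generated over $\mathcal O_K$. ∎
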